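# Walls in graphs with few positive distance eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distance matrix of a distance-preserving subgraph of a hypercube, a half-cube, or a Johnson graph has only one positive eigenvalue. We show that any bound $p$ on the number of positive eigenvalues forces a graph to have walls. Up to an additive error depending only on $p$, the distances of the graph are represented in a root lattice, and they are approximated by a wallspace within the factor 4. For bipartite graphs the factor is 1. Graphs with edge lengths in $\{1,\dots,k\}$ embed into hypercubes with distortion $2^{O(k^6p^4)}$. In particular, the Goemans–Linial conjecture, which is false in general, holds for graphs with bounded integer edge lengths. We also prove that a finitely generated group acts properly on a CAT(0) cube complex iff it has a proper left-invariant integer-valued metric of negative type.

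## 1. Introduction

### 1.1. Basic notions

Graphs $G=(V,E)$ are connected and may be infinite. In a *$k$-weighted graph* each edge has a length in $\{1,\dots,k\}$; ordinary graphs correspond to $k=1$. We write $d$ for the shortest-path metric and call shortest paths *geodesics*. We may assume that every edge is a geodesic, since the other edges can be deleted.

A *wallspace* $\mathfrak W$ on $V$ is a family of bipartitions of $V$, with repetitions allowed, such that the number $d_{\mathfrak W}(u,v)$ of members separating $u$ from $v$ is always finite. Thus $d_{\mathfrak W}$ is the pullback of the metric of a hypercube. Let $\mathbb Z^{(\Lambda)}$ be the group of finitely supported integer vectors indexed by $\Lambda$. Any map $f:V\to\mathbb Z^{(\Lambda)}$ defines the walls $\{f_i<j\},\{f_i\ge j\}$, for which $d_{\mathfrak W}(u,v)=\|f(u)-f(v)\|_1$.

A *root lattice* is a subgroup of a real Hilbert space which has integer inner products and is generated by vectors of squared norm 2, called *roots*. Norms without subscripts are Euclidean.

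### 1.2. Distance-preserving subgraphs

Djoković [Dj] characterized the isometric subgraphs of hypercubes as the bipartite graphs in which the set $W(u,v)=\{x:d(x,u)<d(x,v)\}$ is convex for every edge $uv$. Chepoi [Ch] found a counterpart for Johnson graphs, where the walls are assembled from $W(u,v)$, $W(v,u)$, and the components of the rest of the graph. By Shpectorov's theorem [Sh], the finite graphs isometrically embeddable into $\ell_1$ are the isometric subgraphs of products of half-cubes and hyperoctahedra. Allowing the Gosset graph as a factor gives the hypermetric graphs, classified by Terwilliger and Deza [TD].

Behind these results lies the product of two oriented edges $e=uv$ and $e'=u'v'$,
$$[e,e']=d(u,v')+d(v,u')-d(u,u')-d(v,v').\tag{1}$$
For all the graphs above it is positive semidefinite, so the edges become roots and the classification of root lattices applies.

### 1.3. Negative type and distance eigenvalues

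A kernel has *negative type* if it is the squared distance of a configuration in a Hilbert space. A graph metric has negative type iff (1) is positive semidefinite. Let $n_+(G)$ be the supremum of the numbers of positive eigenvalues of the finite principal submatrices of $(d(u,v))$. The study of this parameter goes back to Graham and Pollak [GP]. One has the hierarchy [DL]
$$\ell_1\text{-embeddable}\ \Rightarrow\ \text{hypermetric}\ \Rightarrow\ \text{negative type}\ \Rightarrow\ n_+\le1 .$$

A central question is how far these implications can be reversed. Roth and Winkler [RW] reversed all of them for bipartite graphs, and Koolen and Shpectorov [KS] classified the distance-regular graphs with $n_+=1$. Goemans and Linial conjectured that finite metrics of negative type embed into $\ell_1$ with bounded distortion, which was refuted by Khot and Vishnoi [KV].

### 1.4. Walls and groups

A function $\psi$ on a group $\Gamma$ has *negative type* if the kernel $\psi(g^{-1}g')$ has. For finitely generated groups, the Haagerup property asks for a proper function of negative type, and property (T) asks that all such functions be bounded. Restricting to the functions $d_{\mathfrak W}(1,g)$ of invariant wallspaces gives the properties PW and FW. These mean, respectively, that $\Gamma$ acts metrically properly on a CAT(0) cube complex, and that every action on such a complex has a fixed point [CN, Ni, Co]. Infinite-dimensional complexes are allowed. Cornulier [Co] also expresses both properties by affine actions on the standard lattices $\mathbb Z^{(\Lambda)}$.

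### 1.5. Main results

Our first theorem reverses the hierarchy up to bounded errors, starting from a much weaker assumption than its last term.

**Theorem 1.** *For every $p\ge1$ there is a constant $C=C(p)$ such that every graph $G$ with unit edge lengths and $n_+(G)\le p$ has the following properties.*

1. *There is a map $\varphi$ from $V$ to a root lattice with $\bigl|\tfrac12\|\varphi(u)-\varphi(v)\|^2-d(u,v)\bigr|\le C$ for all $u,v$.*
2. *There is a wallspace on $V$ with $d-C\le d_{\mathfrak W}\le4d+C$.*
3. *If $G$ is bipartite, there is a wallspace on $V$ with $|d_{\mathfrak W}-d|\le C$.*

For weighted graphs, no classification of the relevant lattices is available, even in negative type. Walls exist nevertheless.

**Theorem 2.** *Every $k$-weighted graph $G$ with $n_+(G)\le p$ has a wallspace with*
$$d\le d_{\mathfrak W}\le 2^{O(k^6p^4)}\,d .$$

Taking $p=1$, we obtain:

**Corollary 1.** *Every $k$-weighted graph of negative type embeds into $\ell_1$ with distortion $2^{O(k^6)}$.*

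For groups, invariance can replace the existence of geodesics.

**Theorem 3.** *Let $\psi$ be an integer-valued function of negative type on a finitely generated group $\Gamma$. There is an invariant wallspace on $\Gamma$ such that $w(g):=d_{\mathfrak W}(1,g)$ is at most a constant times $\psi(g)$, and $w$ is bounded iff $\psi$ is bounded. If $\psi(g^n)=o(n^2)$ for each $g\in\Gamma$, then $w$ and $\psi$ are bounded on the same subsets of $\Gamma$.*

**Corollary 2.** *A finitely generated group has FW iff all its integer-valued functions of negative type are bounded. It has PW iff it has a proper left-invariant integer-valued metric of negative type.*

Several ideas come from earlier work. Summing roots along geodesics from a basepoint is the method of [Sh, Ch]. Assertion (3.4) and the averaging in (3.5) adapt the key lemma of Beke, Goh, Hatami, Jaffe, and Naylor [BGHJN] on idempotent Schur multipliers, which builds on work of Green–Sanders, Goh–Hatami, and Carenini. That method decomposes the matrix (1). To get walls, we must also prove that the pieces vanish on cycles and do not cancel along geodesics. Assertion (4.1) combines the indecomposable vectors of Eichler and Kneser with weak limits, and is close to the decomposition theorem of Chevalier and Hrushovski [CH].

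## 2. Proof of Theorem 1

### 2.1. Properties of graphs with few positive eigenvalues

In this subsection $G$ is $k$-weighted and $n_+(G)\le p$. A *chain* is a finite real combination of oriented edges, where $vu=-uv$. Paths are regarded as chains. The boundary is defined by $\partial(uv)=\delta_v-\delta_u$, and (1) extends to chains as
$$[x,y]=-\sum_{u,v}\partial x(u)\,\partial y(v)\,d(u,v).$$

**(2.1)** *The Gram matrix of any finite family of chains has at most $p$ negative eigenvalues. If $\gamma$ is a $(u,v)$-path, then $[\gamma,\gamma]=2d(u,v)$ and $|[\gamma,e]|\le2k$ for every edge $e$. Distinct edges of a geodesic are orthogonal.*

*Proof.* The map $\partial$ sends a negative definite space of chains injectively to a space on which the distance matrix is positive definite. The other assertions follow from the definition and the triangle inequality. $\square$

Call a finite family $z=(z_i)_{i\in I}$ of integer chains *thin* if $|[z_i,e]|\le4k$ for all $i$ and all edges $e$, and
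$$\Bigl[\sum\alpha_iz_i,\sum\alpha_iz_i\Bigr]\le64k^2\|\alpha\|^2\quad\text{whenever }\sum\alpha_i=0 .$$
The edges of a geodesic form a thin family. Put $h=24k^2p$.

**(2.2)** *For a thin family $z$ there is a subspace $U\subseteq\mathbb R^I$ of dimension at most $p+1$ such that, for every edge $e$, the vector $F_e=([z_i,e])_{i\in I}$ is within Euclidean distance $h$ of $U$.*

*Proof.* Let $F_e^\circ$ be the projection of $F_e$ on the space of vectors with sum zero. There are finitely many distinct such projections. If they span a space of dimension at most $p$, it suffices to add the constant vectors. Otherwise choose $e_0,\dots,e_p$ maximizing the volume spanned by $F^\circ_{e_0},\dots,F^\circ_{e_p}$. For $c\in\mathbb R^{p+1}$ put
$$r=\sum_j c_je_j,\qquad F=\sum_j c_jF^\circ_{e_j},\qquad x=r-\frac1{64k^2}\sum_iF(i)z_i .$$
Since $\sum_iF(i)[z_i,r]=\|F\|^2$, thinness gives $[x,x]\le[r,r]-\|F\|^2/(64k^2)$.

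The chain $x$ depends linearly on $c$, so by (2.1) some $c\ne0$ has $[x,x]\ge0$. After scaling and renumbering, $c_0=1=\max|c_j|$. Then $\|F\|^2\le128k^3(p+1)^2\le h^2$. Thus $F^\circ_{e_0}$ is within $h$ of the span of $F^\circ_{e_1},\dots,F^\circ_{e_p}$. By maximality of the volume, so is every $F_e^\circ$. Add the constant vectors to this span. $\square$

Fix such a subspace for each thin family, and define the norm
$$\|F\|_z=\max\{\|F\|_\infty,\operatorname{dist}(F,U)\}.$$
Then $\|F_e\|_z\le h$ for every edge $e$.

**(2.3)** *For $M\ge1$, the integer vectors with $\|F\|_z\le M$ can be partitioned into at most $(17M)^{p+1}$ classes of Euclidean diameter at most $4M$. In particular, two vectors of one class differ in at most $16M^2$ coordinates.*

*Proof.* The orthogonal projection $u$ of $F$ on $U$ has $\|u\|_\infty\le2M$. By the usual volume estimate, this ball of $(U,\|\cdot\|_\infty)$ is covered by $(1+16M)^{p+1}$ balls of radius $1/4$. Classify the vectors accordingly. If $F,F'$ are in one class, then $\|u-u'\|_\infty\le1/2$. Since $F-F'$ is integral, $|F-F'|\le2|(F-u)-(F'-u')|$ in every coordinate. Hence $\|F-F'\|\le4M$. $\square$

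### 2.2. Finding the roots

For the rest of Section 2, $k=1$ and all constants depend only on $p$. We use two known facts.

**(V)** *A symmetric integer matrix with diagonal entries 2 is positive semidefinite if all its principal submatrices of order at most 10 are.*

For off-diagonal entries $0,\pm1$ this is Vijayakumar's theorem on signed graphs [Vi]. In general, the submatrices of order at most 3 show that the entries lie in $[-2,2]$, and that an off-diagonal entry $\pm2$ makes two rows equal up to sign. One of the two indices can then be deleted.

**(R)** *Every root lattice has an additive map to some $\mathbb Z^{(\Lambda)}$ which doubles inner products.*

Indeed, a root lattice is an orthogonal sum of lattices of types $A,D,E_6,E_7,E_8$ (see [CS], and [LN] for infinite rank). Those of types $A,D$ lie in a standard lattice, where we can repeat each coordinate. For the others, $E_6\subset E_7\subset E_8$ and $\sqrt2E_8$ embeds into $\mathbb Z^8$.

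Let $\gamma$ be an oriented geodesic. Apply (2.3) with $M=h$ to the vectors $F_e=([s,e])_{s\in\gamma}$, and choose one of them in each class that occurs. Two edges of $\gamma$ have the same *type* if each chosen vector takes equal values on them. Put
$$D=16h^2,\qquad T=5^{(17h)^{p+1}}.$$
Then $\gamma$ has at most $T$ types, and each $F_e$ becomes constant on every type after at most $D$ of its coordinates are changed.

We do this for all geodesics. Occurrences of one edge in different geodesics are treated as different objects, so each type belongs to a single geodesic. A type is *large* if it has at least $B$ elements, where $B\ge10D^2$ will be fixed in (2.5). Elements of large types are called *regular*.

For a large type $\sigma$ and an edge $e$, let $[\sigma,e]$ be the majority value of $[s,e]$ over $s\in\sigma$. For fixed $e$, at most $D$ regular edges of any geodesic deviate from the majority values of their types.

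**(2.4)** *For large types $\sigma,\tau$, the number $[\sigma,t]$ has the same value, denoted $[\sigma,\tau]$, for all but at most $2D$ elements $t\in\tau$. Moreover, $[\sigma,\tau]=[\tau,\sigma]$.*

*Proof.* If the first assertion fails, we can greedily find $D+1$ disjoint pairs $t,t'\in\tau$ with $[\sigma,t]\ne[\sigma,t']$. As $B>D(2D+2)$, some $s\in\sigma$ satisfies $[s,t]=[\sigma,t]$ for all the edges in these pairs. Then each pair contains an edge at which $[s,\cdot]$ differs from $[\tau,s]$, a contradiction.

Consequently $[s,t]=[\sigma,\tau]$ outside a proportion $3D/B<1/2$ of $\sigma\times\tau$. This implies the symmetry. $\square$

For regular edges $s,t$ of types $\sigma,\tau$, define
$$K(s,t)=[s,t]-[\sigma,t]-[\tau,s]+[\sigma,\tau].\tag{2}$$
This is a symmetric integer matrix with entries in $[-8,8]$.

**(2.5)** *If $B$ is sufficiently large, then:*

*(a) on the regular edges of one geodesic, $K$ is twice the identity matrix;*

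*(b) for each $s$, every geodesic has at most $3DT$ regular edges $t$ with $K(s,t)\ne0$;*

*(c) principal submatrices of $K$ of order at most $10(p+1)$ have at most $p$ negative eigenvalues.*

*Proof.* On a single geodesic, the last three terms of (2) vanish by (2.1). This proves (a). On any geodesic, $[s,t]\ne[\tau,s]$ for at most $D$ regular edges $t$, and $[\sigma,t]\ne[\sigma,\tau]$ for at most $2DT$. This proves (b).

Let $\bar\sigma$ be the average of the edges of $\sigma$, viewed as a chain. The bounds on the exceptions give
$$\bigl|[s-\bar\sigma,t-\bar\tau]-K(s,t)\bigr|\le20D/B .$$
There are finitely many integer matrices of order at most $10(p+1)$ with entries in $[-8,8]$, and having more than $p$ negative eigenvalues is an open condition. So (c) follows from (2.1) once $B$ is large in terms of $p$. $\square$

**(2.6)** *There is a set of regular edges, called good, on which $K$ is positive semidefinite, and which contains all but at most $C_1=TB+30pDT$ edges of each geodesic.*

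*Proof.* An *obstruction* is a set of at most 10 regular edges on which $K$ is not positive semidefinite. By (2.5c), there are no $p+1$ obstructions that are pairwise orthogonal for $K$. Take a maximal pairwise orthogonal family, and call a regular edge good if it is $K$-orthogonal to all the edges in this family.

By maximality, no obstruction consists of good edges, so (V) applies. A geodesic has at most $TB$ non-regular edges. By (2.5b), at most $10p\cdot3DT$ of its regular edges are not good. $\square$

### 2.3. The embedding

Represent the good edges by vectors $\rho_s$ with $\langle\rho_s,\rho_t\rangle=K(s,t)$. They generate a root lattice $L$. Put $\rho_s=0$ for the other edges, and $\rho(\gamma)=\sum_{s\in\gamma}\rho_s$ for a geodesic $\gamma$.

**(2.7)** *There is a constant $C_2$ such that $|\langle\rho(\gamma),\rho(\gamma')\rangle-[\gamma,\gamma']|\le C_2$ for all geodesics $\gamma,\gamma'$.*

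*Proof.* We must bound the sum of the entries of the matrix
$$Y(s,t)=[s,t]-\langle\rho_s,\rho_t\rangle\qquad(s\in\gamma,\ t\in\gamma').$$
Its entries are integers in $[-4,4]$. By (2.1) and (2.5b), its row sums and column sums have absolute value at most $2+6DT$.

For good $s,t$ we have $Y(s,t)=[\sigma,t]+([\tau,s]-[\sigma,\tau])$. The first term depends on $s$ only through its type, and the second depends on $t$ only through its type. Hence $\operatorname{rank}Y\le2T+2C_1$.

If $Y\neq0$, let $Y_{IJ}$ be a nonsingular submatrix of maximal order. Then $Y=Y_{\bullet J}Y_{IJ}^{-1}Y_{I\bullet}$, and so
$$\mathbf 1^{\mathsf T}Y\mathbf 1=(\mathbf 1^{\mathsf T}Y_{\bullet J})\,Y_{IJ}^{-1}\,(Y_{I\bullet}\mathbf 1).$$
The outer factors have boundedly many entries, all bounded. The middle factor belongs to a finite set depending only on $p$. $\square$

Fix a basepoint $b$, choose a geodesic $\gamma_v$ from $b$ to each vertex $v$, and set $\varphi(v)=\rho(\gamma_v)$. Since $[\gamma_v-\gamma_u,\gamma_v-\gamma_u]=2d(u,v)$, assertion (2.7) gives
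$$\bigl|\|\varphi(v)-\varphi(u)\|^2-2d(u,v)\bigr|\le4C_2 .$$
This proves part 1.

Let $\gamma$ be a geodesic from $u$ to $v$. The chain $\gamma_v-\gamma_u-\gamma$ has zero boundary, so (2.7) also gives
$$\varphi(v)-\varphi(u)=\rho(\gamma)+\xi,\qquad\xi\in L,\quad\|\xi\|^2\le9C_2 .\tag{3}$$
Here $\rho(\gamma)$ is a sum of $j$ pairwise orthogonal roots, with $d(u,v)-C_1\le j\le d(u,v)$.

Let $\iota$ be the map from (R). The images of these roots are orthogonal integer vectors of squared norm 4. By Bessel's inequality, the squares of their entries in any one coordinate sum to at most 4. Thus $\|\iota\rho(\gamma)\|_\infty\le4$. Since $\|\iota\rho(\gamma)\|^2=4j$, we obtain $j\le\|\iota\rho(\gamma)\|_1\le4j$. Also $\|\iota\xi\|_1\le\|\iota\xi\|^2\le18C_2$. Therefore the walls of $\iota\varphi$ satisfy part 2.

If $G$ is bipartite, all values of (1), and hence of (2), are even. Any two roots $\rho_s,\rho_t$ are then orthogonal or equal up to sign, so $L=\sqrt2\,\mathbb Z^{(\Lambda)}$. By (3), the walls of $\varphi/\sqrt2$ satisfy part 3. Theorem 1 is proved.

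## 3. Proof of Theorem 2

Now $G$ is $k$-weighted and $n_+(G)\le p$. A *form* is an integer function $\omega$ on oriented edges with $\omega(vu)=-\omega(uv)$, extended linearly to chains. It is *exact* if it vanishes on all cycles. Each edge $e$ gives the exact form $\omega_e=[\,\cdot\,,e]$. We will decompose these forms into exact forms of which only boundedly many are nonzero on any given edge.

Keep $h=24k^2p$, and put
$$n=400k^2p,\qquad\varepsilon=(23\cdot8^nh)^{-(p+3)},\qquad\Delta=n(4/\varepsilon)^{2n},\qquad R=(\Delta+1)^{4n}.$$

### 3.1. A factorization

**(3.1)** *There are vectors $x_e,y_e$ in a Hilbert space with $[e,e']=\langle x_e,y_{e'}\rangle$, $\|x_e\|\le1$, and $\|y_e\|^2\le n/4$.*

*Proof.* Let $A=([e,e'])$. We claim that there is a matrix $B\succeq0$ with $A+B\succeq0$ and all $B_{ee}\le4k\sqrt p$. By compactness, we may assume that $A$ is finite. If the claim fails, separation of convex sets gives a probability vector $\mu$ such that $\sum\mu_eB_{ee}\ge4k\sqrt p$ whenever $B\succeq0$ and $A+B\succeq0$.

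Take a strictly positive vector $\nu\ge\mu$ with sum $3/2$, and put $S=\operatorname{diag}(\sqrt{\nu_e})$. The matrix $SAS$ has Frobenius norm at most $3k$ and at most $p$ negative eigenvalues. Its negative part $(SAS)_-\succeq0$ therefore has trace at most $3k\sqrt p$. The matrix $B=S^{-1}(SAS)_-S^{-1}$ contradicts the choice of $\mu$, and the claim follows.

Let $a_e$ and $b_e$ be vectors with Gram matrices $A+B$ and $B$. The vectors $(a_e,b_e)$ and $(a_{e'},-b_{e'})$ have inner product $[e,e']$ and squared norms at most $10k\sqrt p$. Rescale the two families by reciprocal factors. $\square$

### 3.2. Cycles and majorities

A cycle is *isometric* if the distance between any two of its vertices is the length of the shorter arc between them. A non-isometric cycle is a sum of two shorter closed walks. By induction on length, a form vanishing on all isometric cycles is exact.

Fix an orientation and an initial vertex of an isometric cycle $Z$ of length $N$. For an integer $0\le i\le2N$, let $\pi_i$ be the longest initial segment of $Z$ which consists of whole edges and has length at most $i/2$. Let $c_i$ be its last vertex. Put
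$$z_i=\pi_i+\pi_{i+N}-\pi_N\qquad(0\le i\le N).$$
Then $z_0=0$, $z_N=Z$, and $z_{i+1}-z_i$ consists of at most two edges.

**(3.2)** *The family $z=(z_i)$ is thin.*

*Proof.* Each $z_i$ is a sum of two paths, so $|[z_i,e]|\le4k$.

For $i\le j$, the vertices $c_i,c_j,c_{i+N},c_{j+N}$ cut $Z$ into four possibly trivial arcs. Two have length less than $(j-i)/2+k$, and two have length less than $(N-j+i)/2+k$. The ends of an arc of length $a$ are at distance $a-\max\{2a-N,0\}$.

Let $J_{ij}=J_{ji}$ be $N$ minus the sum of these four distances. Then $0\le J_{ij}\le8k$, and $J_{ij}=0$ when $2k\le|i-j|\le N-2k$. Each row of $J$ has at most $8k$ nonzero entries, so $J$ has operator norm at most $64k^2$.

If $\sum\alpha_i=0$, the boundary of $\sum\alpha_iz_i$ is $\sum\alpha_i(\delta_{c_i}+\delta_{c_{i+N}})$. Hence $[\sum\alpha_iz_i,\sum\alpha_iz_i]=\alpha^{\mathsf T}J\alpha\le64k^2\|\alpha\|^2$. $\square$

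For a form $\omega$, let $F_\omega=(\omega(z_i))_{0\le i\le N}$, and let $\|\omega\|_*$ be the supremum of $\|F_\omega\|_z$ over all isometric cycles (zero if there are none). It satisfies the triangle inequality, and $\|\omega_e\|_*\le h$ by (2.2).

A nonempty finite set $X$ of forms is a *bunch* with *core* $\kappa$ if $\kappa\notin X$ is a form and, on each edge, at most $\varepsilon|X|$ members of $X$ differ from $\kappa$. A majority of exact forms need not be exact in an arbitrary graph, because cycles may be much longer than $1/\varepsilon$. The spectral assumption removes this difficulty.

**(3.3)** *Let $1\le M\le8^nh$. If all members of a bunch $X$ are exact and satisfy $\|\omega\|_*\le M$, then its core $\kappa$ is exact and $\|\kappa\|_*\le7M$.*

*Proof.* Fix an isometric cycle $Z$. By (2.3), there is $Y\subseteq X$ with $|Y|\ge|X|/(17M)^{p+1}$ whose vectors $F_\omega$ lie in one class. Choose $\omega_0\in Y$, and write $g_\omega=F_\omega-F_{\omega_0}$ for any form $\omega$. For $\omega\in Y$ we have $\|g_\omega\|^2\le16M^2$.

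Call an index $i$ *quiet* if $g_\omega(i)=0$ for at least three quarters of the members of $Y$. At most $64M^2$ indices are not quiet. The index $0$ is quiet, and so is $N$, by exactness.

We prove by induction on $i$ that
$$g_\kappa(i)=g_\omega(i)\quad\text{for at least half of the forms }\omega\in Y.\tag{4}$$
Note that at a quiet index, (4) forces $g_\kappa(i)=0$. The case $i=0$ is clear. For $i>0$, let $j<i$ be the last quiet index before $i$. The chain $z_i-z_j$ has at most $130M^2$ edges. The number of members of $Y$ differing from $\kappa$ on one of these edges is at most
$$130M^2\varepsilon(17M)^{p+1}|Y|\le|Y|/4 .$$
At most another quarter have $g_\omega(j)\ne0=g_\kappa(j)$. All remaining members satisfy $g_\omega(i)=g_\kappa(i)$, which proves (4).

Taking $i=N$, we get $\kappa(Z)=0$. Furthermore, (4) implies $\|F_\kappa\|_\infty\le M$ and
$$\|g_\kappa\|^2\le\frac2{|Y|}\sum_{\omega\in Y}\|g_\omega\|^2\le32M^2 .$$
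Thus $\|F_\kappa\|_z\le7M$. $\square$

### 3.3. Decomposition into atoms

For $1\le i\le n$, say that a nonzero exact form $\omega$ has *level $i$* if $\|\omega\|_*\le8^{n-i}h$ and there is a vector $y_\omega$ with
$$\|y_\omega\|^2\le i/4,\qquad|\omega(e)-\langle x_e,y_\omega\rangle|\le8^{-i}\quad\text{for all }e.\tag{5}$$
A form may have several levels. Each $\omega_e$ has level $n$. Condition (5) implies $|\omega(e)|\le h$. Since $\omega\ne0$, it also implies $\|y_\omega\|\ge7/8$, so only levels $i\ge4$ occur.

**(3.4)** *Every finite set of more than $(4/\varepsilon)^{2n}$ forms of level $i$ contains a bunch.*

*Proof.* Suppose that the vectors $y_\omega$, $\omega\in X$, lie in a ball with center $c$ and radius $r$. Suppose also that on some edge $e$, no value is taken by a proportion $1-\varepsilon/2$ of $X$. Cutting just above or just below a median value splits $X$ into parts $\{\omega(e)\le j\}$ and $\{\omega(e)\ge j+1\}$, each of size at least $\varepsilon|X|/4$.

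The values $\langle x_e,y_\omega\rangle$ on the two parts are separated by a gap of at least $3/4$. So on one part $\pm\langle x_e,y_\omega-c\rangle\ge3/8$ with a fixed sign. The vectors of that part lie in the ball with center $c\pm\frac38x_e$ and squared radius $r^2-9/64$. Replace $X$ by this part.

Initially $r^2\le n/4$, so the process stops after at most $2n$ steps. At least two forms remain, and on each edge $e$ a proportion at least $1-\varepsilon/2$ of them share a value $\kappa(e)$. Removing $\kappa$, if it is present, leaves a bunch. $\square$

An *atom of level $i$* is a form of level $i$ which is not a sum of two forms of levels $i',i''$ with $i'+i''\le i+1$.

**(3.5)** *Each $\omega_e$ is a sum of at most $n$ atoms. On each edge, at most $\Delta$ atoms are nonzero.*

*Proof.* In a splitting as above, $i',i''<i$, since both are at least 4. By induction, a form of level $i$ is a sum of at most $i-1$ atoms.

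Suppose that more than $(4/\varepsilon)^{2n}$ atoms of level $i$ are nonzero on one edge. By (3.4), they contain a bunch $X$, and its core $\kappa$ is nonzero on that edge. Let $\bar y$ be the average of the vectors $y_\omega$, $\omega\in X$. By the variance identity, some $\omega\in X$ satisfies
$$\|\bar y\|^2+\|y_\omega-\bar y\|^2\le i/4 .$$
Put $i'=\lceil4\|\bar y\|^2\rceil$ and $i''=\lceil4\|y_\omega-\bar y\|^2\rceil$, so that $i'+i''\le i+1$.

On every edge, the average of $X$ differs from $\kappa$ by at most $2h\varepsilon\le8^{-i}$. Therefore $\bar y$ and $y_\omega-\bar y$ represent the nonzero forms $\kappa$ and $\omega-\kappa$ as in (5), with errors at most $3\cdot8^{-i}<1/8$. It follows that $i',i''\ge4$, and hence $i',i''<i$. In particular, these errors are admissible at levels $i'$ and $i''$.

By (3.3), $\kappa$ and $\omega-\kappa$ are exact, and both have $\|\cdot\|_*\le8^{n-i+1}h$. They thus have levels $i'$ and $i''$, contrary to $\omega$ being an atom. Summing over the levels gives the bound $\Delta$. $\square$

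### 3.4. Atoms along a geodesic

**(3.6)** *If a geodesic $\gamma$ has $m\ge1$ edges, then $a(\gamma)\ne0$ for at least $m/(8nR)$ atoms $a$.*

*Proof.* Let $e_1,\dots,e_m$ be the edges of $\gamma$, and decompose each $\omega_{e_t}$ as in (3.5). The *weight* of an atom is the number of indices $t$ whose decomposition uses it. The total weight is at most $nm$.

List the atoms used in order of nonincreasing weight. Put $q=\lfloor m/(4R)\rfloor$, and let $Q_j$ consist of the first $q(\Delta+1)^j$ atoms, or of all of them if there are fewer. For some $0\le j<4n$, the set $Q_{j+1}\setminus Q_j$ has total weight at most $m/4$. Write
$$\omega_{e_t}=\alpha_t+\beta_t,$$
where $\alpha_t$ collects the summands in $Q_j$.

The matrix $(\alpha_t(e_s))_{s,t}$ has rank at most $|Q_j|\le m/4$. Choose a set $S$ of at most $|Q_j|$ indices whose rows span its row space. At most $\Delta q(\Delta+1)^j$ atoms outside $Q_j$ are nonzero on some $e_s$ with $s\in S$. By the ordering, their total weight is at most that of $Q_{j+1}\setminus Q_j$. Consequently, at least $m/2$ indices $t$ satisfy
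$$t\notin S\quad\text{and}\quad\beta_t(e_s)=0\ \text{ for all }s\in S .$$

For such a $t$, the orthogonality of the edges of $\gamma$ gives $\alpha_t(e_s)=0$ for $s\in S$, and therefore for all $s$. Hence
$$\beta_t(\gamma)=\omega_{e_t}(\gamma)=[e_t,e_t]\ne0 .$$
So the decomposition of $\omega_{e_t}$ uses an atom $a\notin Q_j$ with $a(\gamma)\ne0$. Every atom outside $Q_j$ has weight at most $nm/(q+1)\le4nR$, and the assertion follows. $\square$

Fix a basepoint. For an atom $a$, let $f_a(v)$ be the value of $a$ on any path from the basepoint to $v$; this is well defined by exactness. By (3.5) and (3.6), the map $f=(f_a)$ has finitely supported values and
$$\frac{d(u,v)}{8nRk}\le\|f(u)-f(v)\|_1\le\Delta h\,d(u,v).$$
Take the walls of $8nRk\,f$. Since $\log(1/\varepsilon)=O(np)$, we have $\log\Delta=O(n^2p)$ and $\log R=O(n^3p)=O(k^6p^4)$. Theorem 2 is proved.

## 4. Proof of Theorem 3

### 4.1. Construction of the walls

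By the standard construction, there are an orthogonal representation of $\Gamma$ on a Hilbert space $\mathcal H$ and a map $b:\Gamma\to\mathcal H$ with dense span such that
$$b(gg')=b(g)+g\,b(g'),\qquad\|b(g)\|^2=2\psi(g).$$
The products $\langle b(g),b(g')\rangle=\psi(g)+\psi(g')-\psi(g^{-1}g')$ are integers.

For $A\subseteq\mathcal H$, let $A^*$ be the set of vectors having integer products with all of $A$, and put $L=b(\Gamma)^{**}$. Then $b(\Gamma)\subseteq L\subseteq b(\Gamma)^*$. Hence $L$ is an invariant, weakly closed group with integer inner products.

A nonzero vector of $L$ is *indecomposable* if it is not a sum of two nonzero orthogonal vectors of $L$. By induction on the squared norm, every vector of $L$ is a finite sum of indecomposable ones. Fix such a sum for each $b(s)$, where $s$ runs over a finite symmetric generating set. Let $P$ be the union of the orbits of the summands, and let $L_P$ be the group generated by $P$. Then $P$ is bounded, has finitely many orbits, and $b(\Gamma)\subseteq L_P$.

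**(4.1)** *Each $x\in L$ is orthogonal to all but finitely many vectors of $P$.*

*Proof.* Otherwise there are distinct $a_n\in P$ with $|\langle x,a_n\rangle|\ge1$ which converge weakly to some $a\in L$. Necessarily $a\ne0$. The integers $\langle a_n,a\rangle$ are eventually equal to $\|a\|^2$. For large $n$, the equality $a_n=a+(a_n-a)$ is therefore a nontrivial orthogonal decomposition, a contradiction. $\square$

Join two distinct vectors of $P$ when they are not orthogonal. This graph is locally finite and has finitely many orbits, so its degrees are bounded. The Gram matrix of $P$ is thus a bounded operator on $\ell_2(P)$, say of norm $C$.

The sets $\{g:\langle b(g),a\rangle\ge j\}$, for $a\in P$ and $j\in\mathbb Z$, define an invariant wallspace, and
$$w(g)=\sum_{a\in P}|\langle b(g),a\rangle|\le\sum_{a\in P}\langle b(g),a\rangle^2\le2C\psi(g).$$

### 4.2. Bounded subsets

Let $\Phi$ be the group of homomorphisms $f:L_P\to\mathbb Z$ with $\|f\|_1:=\sum_{a\in P}|f(a)|<\infty$. In (4.2) and (4.3) we assume that $\psi(g^n)=o(n^2)$ for every $g$.

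**(4.2)** *For each $f\in\Phi$, the function $h_f(g)=f(b(g))$ is bounded.*

*Proof.* The group $L_P$ is the orthogonal sum of the groups generated by the components of the graph $P$. We may therefore assume that $f\ne0$ is supported in one component $P_0$. Let $\Gamma_0$ be the pointwise stabilizer of the support. By local finiteness, $\Gamma_0$ has finite orbits on $P_0$, and it has finite index in the stabilizer of each vector of the support. For $t\in\Gamma_0$,
$$h_f(tg)=h_f(t)+h_f(g).$$

Let $x$ be the $P_0$-component of $b(t)$. The $P_0$-component of $b(t^n)$ is $x+tx+\dots+t^{n-1}x$. These vectors have norm $o(n)$ and lie in one finitely generated integral lattice, on which $|f|$ is at most a constant times the norm. Thus $nh_f(t)=h_f(t^n)=o(n)$, and so $h_f(t)=0$. It follows that $h_f$ is constant on each coset $\Gamma_0g$.

If $s$ is a generator and $h_f(gs)\ne h_f(g)$, then $f(g\,b(s))\ne0$. So $g$ sends one of the chosen summands of $b(s)$ into the support of $f$. Such elements $g$ form finitely many cosets of $\Gamma_0$. Since the Cayley graph is connected, either $h_f$ is constant or each of its values is attained at such an element. Hence $h_f$ takes finitely many values. $\square$

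**(4.3)** *If $w$ is bounded on a subset of $\Gamma$, then so is $\psi$.*

*Proof.* We first show that every bounded sequence $(f_n)$ in $\Phi$ has a subsequence of the form
$$f_n=\sum_{i=1}^r t_{n,i}f^{(i)},\qquad t_{n,i}\in\Gamma,\tag{6}$$
with fixed $f^{(1)},\dots,f^{(r)}\in\Phi$. We use induction on an integer bound for $\|f_n\|_1$, and may assume that all $f_n$ are nonzero.

As $P$ has finitely many orbits, along a subsequence some translates $t_n^{-1}f_n$ are nonzero at one fixed vector. Along a further subsequence they converge pointwise to some $f\in\Phi\setminus\{0\}$. For large $n$ they agree with $f$ on its support, so $\|f_n-t_nf\|_1=\|f_n\|_1-\|f\|_1$. The induction hypothesis applies to $f_n-t_nf$.

Now suppose that $w(g_n)$ is bounded and $\psi(g_n)\to\infty$. Apply (6) to $f_n=\langle b(g_n),\cdot\rangle$, for which $\|f_n\|_1=w(g_n)$. The cocycle identity gives
$$2\psi(g_n)=f_n(b(g_n))=\sum_{i=1}^r\bigl(h_{f^{(i)}}(t_{n,i}^{-1}g_n)-h_{f^{(i)}}(t_{n,i}^{-1})\bigr).$$
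The right-hand side is bounded by (4.2), a contradiction. $\square$

Finally, suppose only that $w$ is bounded on $\Gamma$. By the mean ergodic theorem, $b(g^n)/n$ converges in norm for every $g$. Its limit is orthogonal to $P$, since $|\langle b(g^n),a\rangle|\le w(g^n)$. As $P$ has dense span, the limit is zero. Thus $\psi(g^n)=o(n^2)$, and (4.3) shows that $\psi$ is bounded. Theorem 3 is proved.

### 4.3. Proof of Corollary 2

Wall distances are integer-valued and of negative type, and adding the discrete metric turns them into metrics with the same properties. This gives one direction of each equivalence. The other directions follow from Theorem 3, because an invariant metric satisfies $\psi(g^n)\le n\psi(g)$. $\square$

## 5. Concluding remarks

**(5.1)** The factor 4 in Theorem 1 cannot be replaced by 1. The Gosset graph has negative type but is not an $\ell_1$-graph [DL]. Its $m$th Cartesian power has $n_+=1$ and contains on the diagonal a copy of its metric multiplied by $m$. Embeddings of these powers with bounded additive error would give, in the limit, an isometric embedding of the Gosset graph into $\ell_1$.

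**(5.2)** Both parameters are needed in Theorem 2. Expanders on $p$ vertices require distortion $\Omega(\log p)$ [LLR]. The metrics of [KV] can be approximated by rational metrics of negative type. After scaling, these are integer-weighted complete graphs with $n_+=1$ and unbounded distortion. We do not know whether the bound can be made polynomial in $k$ and $p$.

**(5.3)** The sets $W(u,v)$ can be far from convex already when $n_+\le2$. Take the half-cube of even subsets of $\{a_1,b_1,\dots,a_m,b_m\}$, with $m$ even. Add a vertex $v$ adjacent to $u=\emptyset$ and to all pairs $\{a_i,b_i\}$. The old distances are unchanged, so $n_+\le2$ by interlacing. The set $W(u,v)$ consists of the subsets containing no pair $\{a_i,b_i\}$. Starting from $\{a_1,\dots,a_m\}$, add $b_1,b_2$, remove $a_1,a_2$, add $b_3,b_4$, and so on. This geodesic enters or leaves $W(u,v)$ at every step. The correction terms in (2) remove such oscillations.

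**(5.4)** The group $\mathrm{SL}_2(\mathbb Z[\sqrt2])$ has both the Haagerup property and FW [Co]. It therefore has a proper function of negative type, although by Corollary 2 all the integer-valued ones are bounded. We do not know whether the assumption $\psi(g^n)=o(n^2)$ can be removed from the last assertion of Theorem 3.
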